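\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathtt{T}}
\newcommand{\F}{\mathtt{F}}
\newcommand{\err}{\mathtt{err}}
\newcommand{\round}{\mathtt{round}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Viol}{\mathrm{Viol}}
\newcommand{\Wtot}{W_{\mathrm{tot}}}
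\newcommand{\pt}[2]{\langle #1,#2\rangle}

\title{The Low Degree Threshold of Random $k$-SAT to Second Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the search for a satisfying assignment of a random $k$-SAT formula with $n$ variables and $\alpha n$ clauses. Efficient algorithms are known up to $\alpha=\frac{2^k}{k}(\log k+\log\log k+O_k(1))$, but low degree polynomials were known to fail only above roughly $4.911\cdot 2^k\log k/k$. Bresler and Huang, who proved the latter bound, conjectured that $4.911$ can be replaced by $1$.

We prove this conjecture and also determine the second order term. For an absolute constant $C$ and all large $k$, polynomials of degree $o(n)$ succeed with probability $o(1)$ once $\alpha\ge\frac{2^k}{k}(\log k+\log\log k+C)$, and local algorithms succeed with probability $e^{-\Omega(n)}$. This holds even if a small fraction of clauses may be violated. Conversely, a local algorithm solves this relaxed problem at $\alpha=\frac{2^k}{k}(\log k+\log\log k-2)$. The hardness results come from a multiscale overlap gap property, which also shows that every cluster of solutions has small diameter.
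\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A random $k$-SAT formula consists of $m=\lfloor\alpha n\rfloor$ clauses on $n$ Boolean variables, each clause being a disjunction of $k$ independent uniform literals. For large $k$, solutions exist with high probability up to clause density $\alpha=2^k\log2-O_k(1)$ \cite{DSS22}. All known efficient algorithms stop at a density smaller by a factor of order $k/\log k$. This paper locates the point where two broad classes of algorithms stop. It is convenient to write
\[
\alpha_k(a)=\frac{2^k}{k}\,(\log k+\log\log k+a).
\]

Statistical physics predicts that the solution space breaks into clusters at density $\alpha_k(O_k(1))$ \cite{KMRSZ07}. Achlioptas and Coja-Oghlan \cite{AC08} proved shattering from density $(1+o_k(1))2^k\log k/k$, and Coja-Oghlan's algorithm \texttt{Fix} \cite{Coj10} finds solutions up to $(1-o_k(1))2^k\log k/k$. The lower order terms have recently been made rigorous. Wang, Yin, Yu, and Zhang \cite{WYYZ26a} showed that the reconstruction threshold is $\alpha_k(\gamma_*+o_k(1))$ with $\gamma_*\approx0.871$. The same authors \cite{WYYZ26b}, and concurrently Galanis, \v{S}tefankovi\v{c}, and Zhang \cite{GSZ26}, gave polynomial-time algorithms that sample solutions, and in particular find them, up to this threshold.

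Negative results are much less precise. Shattering concerns typical solutions, and an algorithm is free to look for atypical ones. Individual algorithms have been analyzed in \cite{Het16,CHH17}, and a class of sequential local algorithms for NAE-$k$-SAT in \cite{GS17}. The closest work to ours is that of Bresler and Huang \cite{BH22}, who ruled out low degree polynomials and local algorithms at density $\kappa2^k\log k/k$ for every $\kappa>\kappa^*\approx4.911$. Their theorem on polynomials applies to degree $O(n/\log n)$ and success probability very close to $1$. Huang and Sellke \cite{HS25} upgraded it to show that degree $o(n)$ polynomials succeed with probability $o(1)$. To our knowledge the density has not been lowered since \cite{BH22}. That paper conjectures that every $\kappa>1$ is hard, and shows that its own method cannot go below $\kappa\approx1.716$.

\begin{table}[ht]
\centering
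\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Reference & Algorithms ruled out & Clause density\\
\hline\hline
\cite{CHH17} & Walksat & $O_k(2^k\log^2k/k)$\\
\hline
\cite{Het16} & Survey Propagation guided decimation & $(1+o_k(1))2^k\log k/k$\\
\hline
\cite{BH22,HS25} & Low degree polynomials, local algorithms & $(\kappa^*+o_k(1))2^k\log k/k$\\
\hline\hline
This paper & Low degree polynomials, local algorithms & $2^k(\log k+\log\log k+O_k(1))/k$\\
\hline
\end{tabular}
\caption{Densities at which algorithms for random $k$-SAT are known to fail.}
\label{tab:results}
\end{table}

We show that both classes fail at density $\alpha_k(C)$ for an absolute constant $C$; see Table~\ref{tab:results}. This proves the conjecture of \cite{BH22}, and it matches the best polynomial-time algorithms in the $\log\log k$ term as well. We also give a local algorithm that nearly satisfies the formula at density $\alpha_k(-2)$. So, for the approximate search problem to which our hardness results apply, the threshold of both classes is $\alpha_k(O_k(1))$.

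\subsection{Hardness via Overlap Gaps}

Our proof belongs to the overlap gap property (OGP) program of Gamarnik and Sudan \cite{GS14}. In this program one shows that a certain arrangement of solutions does not exist, and that a successful stable algorithm would produce it. Rahman and Vir\'ag \cite{RV17} introduced arrangements of many solutions (multi-OGPs), and \cite{CGPR19} let the solutions belong to an ensemble of correlated instances. Gamarnik, Jagannath, and Wein \cite{GJW20} applied the method to low degree polynomials. Wein \cite{Wei22} obtained the sharp constant for independent sets by selecting solutions one at a time along an interpolation path, each lowering a first moment exponent. Bresler and Huang adapted this scheme to $k$-SAT.

We keep this scheme, along with the entropy and energy terms of \cite{BH22}. What is new is the rule for selecting solutions and the bound on their entropy. To handle small success probabilities we follow \cite{HS25}, interpolating by a reversible Markov chain and applying a correlation inequality to success and stability jointly.

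\subsection{Notation}

Logarithms are natural and $[n]=\{1,\dots,n\}$. We write $\Delta(x,y)$ for the fraction of coordinates in which $x,y\in\{\T,\F,\err\}^n$ differ, and $x[I]$ for the restriction of $x$ to a set $I$ of coordinates. We always take $k$ larger than an absolute constant, and then $n$ large in terms of $k$ and the other fixed parameters. Asymptotic notation refers to $n\to\infty$ unless it carries a subscript $k$.

\paragraph{Organization.}
Section~\ref{sec:results} states the results and Section~\ref{sec:sketch} explains the ideas. Section~\ref{sec:ldp} reduces hardness for polynomials to three propositions and proves the first. The second, which is the multi-OGP, is proved in Section~\ref{sec:ogp}, and the third in Section~\ref{sec:stability}. Section~\ref{sec:local} treats local algorithms, Section~\ref{sec:achieve} proves achievability, and Section~\ref{sec:discussion} lists open problems.

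\section{Results}\label{sec:results}

We use the model and definitions of \cite{BH22}. The formula $\Phi$ is an ordered list of $m=\lfloor\alpha n\rfloor$ clauses, whose $km$ literals are i.i.d.\ uniform among the $2n$ literals.

\begin{definition}[Approximate satisfaction]
An assignment $y\in\{\T,\F\}^n$ \emph{$\nu$-satisfies} $\Phi$ if it violates at most $\nu m$ clauses. A string $x\in\{\T,\F,\err\}^n$ \emph{$(\eta,\nu)$-satisfies} $\Phi$ if $\Delta(x,y)\le\eta$ for some $y$ that $\nu$-satisfies $\Phi$.
\end{definition}

All our hardness results are in the following regime, where $k_0$ is an absolute constant:
\begin{equation}\label{eq:regime}
k\ge k_0,\qquad 10^6\le a\le\log k,\qquad \alpha\ge\alpha_k(a),\qquad
\eta=\frac{a}{10^5\,k\log k},\qquad \nu=\frac{1}{2^k\log^3k}.
\end{equation}
The main case is $a=10^6$; larger $a$ allows a larger error tolerance $\eta$. We have not optimized any constants.

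\subsection{Hardness for Low Degree Polynomials}

Encode $\Phi$ by the $2nkm$ indicators specifying which literal occupies each position. A \emph{random degree-$D$ polynomial} is a map $f(\Phi,\omega)\in\mathbb R^n$, with $\omega$ independent of $\Phi$, whose coordinates are polynomials of degree at most $D$ in these indicators for each fixed $\omega$. The map $\round$ acts coordinatewise, sending $[1,\infty)$ to $\T$, $(-\infty,-1]$ to $\F$, and $(-1,1)$ to $\err$.

\begin{theorem}[Hardness for low degree polynomials]\label{thm:ldp}
Assume \eqref{eq:regime} and let $n\ge n_0(k,a,\alpha)$. Let $\gamma\ge1$ and $1\le D\le n/\gamma$. Every random degree-$D$ polynomial $f$ with $\E\|f(\Phi,\omega)\|_2^2\le\gamma n$ satisfies
\[
\P\big[\round(f(\Phi,\omega))\text{ $(\eta,\nu)$-satisfies }\Phi\big]
\le\left(k^3\,\frac{\gamma D}{n}\log\frac{en}{\gamma D}\right)^{1/2}.
\]
In particular, this probability is $o(1)$ if $\gamma D=o(n)$.
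\end{theorem}

The theorem follows from a bound valid for any algorithm in terms of its noise sensitivity, Corollary~\ref{cor:stable}.

\subsection{Hardness for Local Algorithms}

The \emph{factor graph} of $\Phi$ has a vertex for each variable and each clause, and a signed edge for each occurrence of a variable in a clause. An \emph{$r$-local algorithm} puts i.i.d.\ labels on the vertices and edges. It then sets each variable by applying a fixed rule to the isomorphism class of its rooted, signed, labelled neighborhood of radius $r$.

\begin{theorem}[Hardness for local algorithms]\label{thm:local}
Assume \eqref{eq:regime} and fix $r$. There is $c>0$ such that, for all large $n$, every $r$-local algorithm $\cA$ satisfies
\[
\P\big[\cA(\Phi)\text{ $(\eta/2,\nu/2)$-satisfies }\Phi\big]\le e^{-cn}.
\]
\end{theorem}

The corresponding bound in \cite[Theorem 2.13]{BH22}, for $\kappa>\kappa^*$, is $\exp(-n^{1/3}/\mathrm{polylog}(n))$.

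Given $\kappa>1$, take $a=\min\{1,(\kappa-1)/2\}\log k$. For large $k$ we have $\kappa2^k\log k/k\ge\alpha_k(a)$, $\eta=\Omega_k(1/k)$, and $\nu/2\ge k^{-2}2^{-k}$. Thus Theorems~\ref{thm:ldp} and~\ref{thm:local} extend both hardness theorems of \cite{BH22}, with their original tolerances, to all $\kappa>1$. This is \cite[Conjecture 2.7]{BH22}.

\subsection{Diameter of Solution Clusters}

Slightly below reconstruction, two independent uniform solutions are with high probability joined by a path of solutions that flips one variable at a time \cite{WYYZ26a}. Our multi-OGP shows that in the regime \eqref{eq:regime} there is no wide cluster at all, typical or not.

\begin{theorem}[All clusters are narrow]\label{thm:diam}
Assume \eqref{eq:regime}. For large $n$, the following holds with probability at least $1-e^{-n}$. If $x^0,\dots,x^N$ all $\nu$-satisfy $\Phi$ and $\Delta(x^{t-1},x^t)\le\eta$ for all $t\in[N]$, then $\Delta(x^0,x^N)<120/a$.
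\end{theorem}

\subsection{Achievability}

The running time guarantees of \cite{WYYZ26b,GSZ26} do not by themselves place those samplers in either of our classes. The next theorem shows that the $\log\log k$ term is attained within both.

\begin{theorem}\label{thm:achieve}
Let $k$ be sufficiently large, let $0.9\cdot2^k\log k/k\le\alpha\le\alpha_k(-2)$, and let $\nu_0=2^{-k}e^{-\sqrt k/\log k}$.
\begin{enumerate}[label=(\alph*)]
\item For some $r=r(k)$, an $r$-local algorithm $\nu_0$-satisfies $\Phi$ with probability $1-o(1)$.
\item For every $\eta_0>0$ there are $D,\gamma$ independent of $n$ and a random degree-$D$ polynomial $f$ with $\E\|f\|_2^2\le\gamma n$ such that $\round(f)$ $(\eta_0,\nu_0)$-satisfies $\Phi$ with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

Here $\nu_0$ is far smaller than the tolerance $\nu$ in \eqref{eq:regime}. We do not claim that the output is close to an exact solution. That stronger guarantee is given by \cite[Theorem 2.14]{BH22} at density $(1-\eps)2^k\log k/k$.

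\section{Sketch of Main Ideas}\label{sec:sketch}

This section is motivation only and is not used in the proofs. Write $\alpha=2^k\lambda/k$, and measure distances and first moment exponents in units of $n/k$.

\paragraph{Entropy and energy.}
The expected number of tuples of solutions with a given overlap structure is governed by two terms \cite{BH22}. The entropy counts tuples. The energy is $\lambda$ times the expected number of distinct patterns that the tuple shows on the variables of a random clause. Suppose we extend a tuple by flipping $\delta n/k$ variables that have never been flipped before. The entropy grows by about $\delta\log(ek/\delta)$ and the energy by about $\lambda(1-e^{-\delta})$. For $\delta$ of order $1/\log k$, the energy wins once $\lambda\ge\log k+\log\log k+C$.

There are two obstacles to using this calculation. The first assignment has entropy $k\log2$, so a very long chain is needed to make the exponent negative. Moreover, an algorithm may flip the same variables repeatedly, creating entropy without creating new patterns.

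\paragraph{Blocks.}
In \cite{BH22} each assignment is compared with up to $k$ predecessors, so patterns of probability much larger than $1/k$ may already be exhausted. This is the source of their constant factor. We instead cut the chain into blocks of $\mathrm{polylog}(k)$ assignments. Different blocks are at distance at least $3\log k$, so their energies essentially add. Starting a new block costs entropy $O(\log^2k)$, which the block repays. Spreading the cost of a root over many descendants is also the principle of the branching OGP of Huang and Sellke \cite{HS21}, although we need only a single path.

\paragraph{Last exits and a ruler schedule.}
Within a block we select assignments by their energy increment, which we call novelty, and then bound their entropy. The $\ell$th assignment is taken just after the \emph{last} time that the novelty is below a threshold $r_\ell$. Every later assignment therefore has novelty at least $r_\ell$ relative to the first $\ell$ assignments. The thresholds vary like the marks on a ruler. If a variable keeps its value across a high mark and flips at a lower one, this flip provably creates new patterns (Lemma~\ref{lem:charge}), and these pay for its entropy.

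\paragraph{Crossings.}
This leaves the flips that occur at successively higher marks. Record for each variable the set of assignments in the block where it differs from the first. Two variables whose sets cross show all four patterns, which yields extra energy. If few pairs cross, the sets nearly form a laminar family, and a laminar family has only linearly many members. Applying this dichotomy at each scale of the ruler reduces the unpaid entropy to $O(1)$ per flipped variable, which is the precision needed for the second order term.

\section{Proof of Hardness for Low Degree Polynomials}\label{sec:ldp}

In Sections~\ref{sec:ldp}--\ref{sec:local} we assume \eqref{eq:regime}. Let $T=2^J$ be the power of two in $[\log^3k,2\log^3k)$, and set
\[
\delta=\frac{a}{2000\log k},\qquad B=\left\lceil\frac{10k}{a\delta T}\right\rceil,\qquad k'=k-k^{2/3},\qquad\theta=\frac{k'}{n}.
\]
Then $\eta=\delta/(50k)$. For $k_0$ large enough, uniformly in $a$,
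\begin{equation}\label{eq:params}
\frac{500}{\log k}\le\delta\le\frac1{2000},\qquad
\delta T\ge4\log^2k,\qquad
\frac{10k}{a}\le B\delta T\le\frac{11k}{a},\qquad
BT\le k^2,\qquad
90J^6\le\frac{\log k}{2}.
\end{equation}

\subsection{The Interpolation Path}

Fix an integer $1\le b\le\eta n$. Put $\eps=b\theta\le\delta/50$ and $K=\lceil k/\eps\rceil$, so that $K\le3n/b$.

\begin{definition}[Interpolation path]
Let $\Phi^{(0)}=\Phi$. For $t\in[K]$, obtain $\Phi^{(t)}$ from $\Phi^{(t-1)}$ by replacing each clause, independently with probability $1-e^{-\eps}$, by a fresh uniform clause. We abbreviate $\Phi'=\Phi^{(1)}$.
\end{definition}

We record time in extra coordinates, so that moving the instance and moving the assignment can be treated alike. Let $V=[n]\sqcup([K]\times[b])$ and identify $\T,\F$ with $1,0$. For an assignment $x$ and $0\le t\le K$, the \emph{point} $\pt xt\in\{0,1\}^V$ equals $x$ on $[n]$ and $\mathbf 1\{s\le t\}$ on $\{s\}\times[b]$. It is \emph{valid} if $x$ $\nu$-satisfies $\Phi^{(t)}$.

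The \emph{mass} of $U\subseteq V$ is $\mu(U)=\theta|U|$. The distance $d(z,z')$ is the mass of the set on which $z$ and $z'$ differ. Thus
\begin{equation}\label{eq:dist}
d\big(\pt xt,\pt{x'}{t'}\big)=k'\Delta(x,x')+\eps|t-t'|.
\end{equation}

\subsection{Novelty and the Forbidden Structure}

Let $I\subseteq V$ contain each coordinate independently with probability $1-e^{-\theta}$. Then $I$ misses a set $U$ with probability $e^{-\mu(U)}$.

\begin{definition}[Novelty]
The \emph{novelty} of a point $z$ relative to a nonempty set $Y$ of points is
\[
w(z\mid Y)=-\log\P\big[z[I]=y[I]\text{ for some }y\in Y\big].
\]
\end{definition}

\begin{lemma}\label{lem:novelty}
Novelty has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $w(z\mid Y)=0$ for $z\in Y$, and $|w(z\mid Y)-w(z'\mid Y)|\le d(z,z')$.
\item $w(z\mid Y)\ge\mu(\{i:z_i\ne y_i\text{ for all }y\in Y\})$.
\item $w(z\mid Y)\ge\min_{y\in Y}d(z,y)-\log|Y|$.
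\end{enumerate}
\end{lemma}
\begin{proof}
The first claim in (a) is clear. For the second, let $U$ be the set where $z$ and $z'$ differ. If $I$ misses $U$ and $z'$ agrees with some $y\in Y$ on $I\setminus U$, then $z[I]=y[I]$. These two events are independent and have probabilities $e^{-d(z,z')}$ and at least $e^{-w(z'\mid Y)}$. Hence $w(z\mid Y)\le w(z'\mid Y)+d(z,z')$, and we may swap $z$ and $z'$. For (b), agreement requires $I$ to miss the indicated set. Part (c) is a union bound.
\end{proof}

For $\ell\ge1$ let $v(\ell)$ be the largest $j$ such that $2^j$ divides $\ell$, and set $r_\ell=\delta(v(\ell)+1)^2$.

\begin{definition}[Blocks and constellations]
For points $y^0,\dots,y^{T-1}$, write $y^{<p}=\{y^0,\dots,y^{p-1}\}$ and $w_\ell=w(y^\ell\mid y^{<\ell})$. The sequence is a \emph{block}, with \emph{root} $y^0$ and \emph{weight} $W=\sum_{\ell=1}^{T-1}w_\ell$, if
\begin{enumerate}[label=(B\arabic*),leftmargin=40pt]
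\item $w(y^\ell\mid y^{<p})\ge r_p$ for all $1\le p\le\ell<T$;
\item $w_\ell\le r_\ell+\delta$ for all $1\le\ell<T$.
\end{enumerate}
A \emph{constellation} is a sequence of $B$ blocks such that
\begin{enumerate}[label=(C\arabic*),leftmargin=40pt]
\item points in different blocks are at distance at least $3\log k$;
\item each root but the first is within distance $4\log k$ of a point in an earlier block.
\end{enumerate}
\end{definition}

For $j\in[J]$, exactly $T2^{-j}$ indices $\ell\in[T-1]$ have $v(\ell)=j-1$. Also $\sum_{j\ge1}j^22^{-j}=6$ and $\sum_{j\ge1}j^42^{-j}=150$. Since $r_\ell\le w_\ell\le r_\ell+\delta\le2r_\ell$, every block satisfies
\begin{equation}\label{eq:weights}
\delta T\le W\le\sum_{\ell=1}^{T-1}(r_\ell+\delta)\le7\delta T,\qquad\sum_{\ell=1}^{T-1}w_\ell^2\le600\delta^2T.
\end{equation}

\subsection{Outline of the Proof}

We need three propositions. The first is deterministic and is proved in Subsection~\ref{subsec:construct}.

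\begin{proposition}\label{prop:construct}
Let $z^0,\dots,z^N$ be points with $d(z^{t-1},z^t)\le\delta$ for all $t\in[N]$ and $d(z^0,z^N)\ge110k/a$. Then there is a constellation whose points all belong to $\{z^0,\dots,z^N\}$.
\end{proposition}

\begin{proposition}[Ensemble multi-OGP]\label{prop:ogp}
For large $n$, uniformly in $b$, the probability that some constellation consists of valid points is at most $e^{-n}$.
\end{proposition}

\begin{proposition}\label{prop:stability}
The interpolation path has the following properties.
\begin{enumerate}[label=(\alph*)]
\item For any set $\cS$ of formulas, $\P[\Phi\in\cS,\ \Phi'\in\cS]\ge\P[\Phi\in\cS]^2$.
\item For any deterministic degree-$D$ polynomial $f$, $\E\|f(\Phi)-f(\Phi')\|_2^2\le2\eps D\,\E\|f(\Phi)\|_2^2$.
\item For any symmetric set $E$ of pairs of formulas,
\[
\P\big[(\Phi^{(t-1)},\Phi^{(t)})\in E\text{ for all }t\in[K]\big]\ge\P[(\Phi,\Phi')\in E]^K.
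\]
\end{enumerate}
\end{proposition}

We first derive their consequences. For $x,x'\in\{\T,\F,\err\}^n$, let $\Delta_0(x,x')$ be the fraction of coordinates $i$ with $\{x_i,x_i'\}=\{\T,\F\}$.

\begin{corollary}[Hardness for stable algorithms]\label{cor:stable}
For large $n$, every integer $1\le b\le\eta n$, and every map $\cA$ from formulas to $\{\T,\F,\err\}^n$,
\[
\P\big[\cA(\Phi)\text{ $(\eta,\nu)$-satisfies }\Phi\big]^2\le e^{-b/3}+\P\big[\Delta_0(\cA(\Phi),\cA(\Phi'))>\eta\big].
\]
\end{corollary}
\begin{proof}
Let $\cS$ be the set of formulas $\Psi$ that are $(\eta,\nu)$-satisfied by $\cA(\Psi)$. For each $\Psi\in\cS$, fix a $\nu$-satisfying assignment $x(\Psi)$ with $\Delta(x(\Psi),\cA(\Psi))\le\eta$. Let $E$ be the set of $(\Psi,\Psi')\in\cS^2$ with $\Delta_0(\cA(\Psi),\cA(\Psi'))\le\eta$. Such pairs have $\Delta(x(\Psi),x(\Psi'))\le3\eta$.

Suppose all consecutive pairs on the interpolation path lie in $E$. Then the points $z^t=\pt{x(\Phi^{(t)})}{t}$ are valid. By \eqref{eq:dist}, $d(z^{t-1},z^t)\le3k\eta+\eps\le\delta$ and $d(z^0,z^K)\ge\eps K\ge k$. Proposition~\ref{prop:construct} then gives a constellation of valid points. Propositions~\ref{prop:ogp} and~\ref{prop:stability}(c) now imply
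\[
\P[(\Phi,\Phi')\in E]\le e^{-n/K}\le e^{-b/3}.
\]
The claim follows from Proposition~\ref{prop:stability}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
Let $s=\gamma D/n\in[1/n,1]$ and $b=\lceil3\log(e/s)\rceil\le4\log(e/s)$. Then $b\le\eta n$ for large $n$. Fix $\omega$ and let $\cA=\round\circ f(\cdot,\omega)$. If $\Delta_0(\cA(\Phi),\cA(\Phi'))>\eta$, then $\|f(\Phi,\omega)-f(\Phi',\omega)\|_2^2>4\eta n$. By Proposition~\ref{prop:stability}(b) and Markov's inequality, this has probability at most $\eps D\,\E_\Phi\|f(\Phi,\omega)\|_2^2/(2\eta n)$.

Apply Corollary~\ref{cor:stable}, average over $\omega$, and use Jensen's inequality. The overall success probability $p$ satisfies
\[
p^2\le e^{-b/3}+\frac{\eps D\gamma}{2\eta}\le s+\frac{2k}{\eta}\,s\log\frac es\le k^3s\log\frac es,
\]
where we used $\eps\le bk/n$ and $1/\eta\le k\log k$.
\end{proof}

\begin{remark}
The paper \cite{HS25} rounds $f_i$ by comparing it with an independent uniform threshold in $[-1,1]$. Including these thresholds in $\omega$ gives $\E\Delta_0\le\E\|f(\Phi)-f(\Phi')\|_1/(2n)\le\sqrt{\eps D\gamma}$. So the success probability is $o(1)$ for $\gamma D=o(n)$ under this rounding as well.
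\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
Take $b=1$. If $\Delta(x^0,x^N)\ge120/a$, the valid points $\pt{x^t}{0}$ satisfy the hypotheses of Proposition~\ref{prop:construct}. By Proposition~\ref{prop:ogp}, such a sequence exists with probability at most $e^{-n}$.
\end{proof}

\subsection{Extracting a Constellation from a Long Path}\label{subsec:construct}

\begin{proof}[Proof of Proposition~\ref{prop:construct}]
The first root is $z^0$. We choose the remaining points by two rules.
\begin{itemize}
\item If $y^0,\dots,y^{\ell-1}$ have been chosen in the current block and $\ell<T$, let $t$ be the largest index with $w(z^t\mid y^{<\ell})<r_\ell$. Set $y^\ell=z^{t+1}$.
\item If a block other than the $B$th has just been completed, let $t$ be the largest index such that $z^t$ is at distance less than $3\log k$ from some chosen point. The next root is $z^{t+1}$.
\end{itemize}
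In both rules the most recently chosen point satisfies the condition, so $t$ exists and the chosen indices increase. As long as $t<N$, maximality of $t$ gives (B1) and (C1). The bound $d(z^t,z^{t+1})\le\delta$ and Lemma~\ref{lem:novelty}(a) give (B2) and (C2).

It remains to check that $t<N$ at each step. A coordinate where $y^\ell$ differs from its root first differs from the root in some $y^p$ with $p\le\ell$. By Lemma~\ref{lem:novelty}(b) and \eqref{eq:weights}, $d(y^\ell,y^0)\le\sum_{p\le\ell}w_p\le7\delta T$. Each new root is within $4\log k\le\delta T$ of an earlier point. So all points chosen so far are within $8B\delta T$ of $z^0$.

By \eqref{eq:params}, $d(z^0,z^N)\ge10B\delta T$. Hence $z^N$ is at distance at least $2\delta T\ge3\log k$ from every chosen point. Lemma~\ref{lem:novelty}(c) also gives $w(z^N\mid y^{<\ell})\ge2\delta T-\log T\ge\delta J^2\ge r_\ell$. Thus $z^N$ satisfies the condition of neither rule.
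\end{proof}

\section{Proof of the Ensemble Multi-OGP}\label{sec:ogp}

\subsection{Proof Outline}

We prove Proposition~\ref{prop:ogp} by the first moment method. Let $\Wtot$ be the sum of the weights of the blocks of a constellation. By \eqref{eq:params} and \eqref{eq:weights},
\begin{equation}\label{eq:wtot}
\Wtot\ge B\delta T\ge10k/a.
\end{equation}
We bound both the energy and the entropy in terms of weight.

\begin{lemma}[Energy bound]\label{lem:energy}
For large $n$, every fixed constellation satisfies
\[
\theta\log\P[\text{all its points are valid}]\le-(\log k+\log\log k+a/2)\,\Wtot.
\]
\end{lemma}

Given a block, the \emph{column} of $i\in V$ is $c_i=\{\ell:y_i^\ell\ne y_i^0\}\subseteq[T-1]$. The \emph{entropy} $H$ of the block is the Shannon entropy of $c_i$ for $i$ uniform in $[n]$. This is the overlap entropy of its assignments in the sense of \cite{BH22}. The following bound is the main technical step of the paper.

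\begin{proposition}[Entropy bound]\label{prop:entropy}
For large $n$, every block satisfies $k'H\le(\log(k/\delta)+186)\,W$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:ogp}]
The \emph{type} of a constellation consists of the times of its $BT$ points, the position of the first point witnessing (C2) for each root after the first, and the empirical distribution of $(c_i)_{i\in[n]}$ for each block. Since $K\le3n$ and $B,T$ do not depend on $n$, there are $n^{O(1)}$ types. The times determine the columns outside $[n]$, so the type determines the weight and the entropy of every block.

We count the constellations of a given type. The first root has at most $2^n\le e^{k/\theta}$ choices. Given its root, a block of entropy $H$ has at most $e^{nH}=e^{k'H/\theta}$ choices, by the usual bound on a multinomial coefficient. The assignment of each later root lies in a known Hamming ball of radius $\rho n$, where $\rho=4\log k/k'$. This ball has size at most $\exp(n\rho\log(e/\rho))\le\exp(4\log^2k/\theta)$, and $4\log^2k\le\delta T\le W$. By Proposition~\ref{prop:entropy}, \eqref{eq:wtot}, and $1/\delta\le\log k$, the number $\mathcal N$ of constellations of this type satisfies
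\[
\theta\log\mathcal N\le k+(\log(k/\delta)+187)\Wtot\le(\log k+\log\log k+187+a/10)\,\Wtot.
\]
By Lemma~\ref{lem:energy}, the expected number of them consisting of valid points is at most
\[
\exp\big(-(0.4a-187)\Wtot/\theta\big)\le\exp(-0.2a\Wtot/\theta)\le e^{-2n}.
\]
Summing over types completes the proof.
\end{proof}

\subsection{Lower Bounding the Energy}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
Fix a clause index. Let $C_t$ be the clause with this index in $\Phi^{(t)}$, and let $Z\subseteq[K]$ be the set of steps at which it is resampled. Say that $Z$ \emph{separates} $t$ and $t'$ if it meets $(\min(t,t'),\max(t,t')]$. Given $Z$, the clauses $C_t,C_{t'}$ are uniform; they are independent if $Z$ separates $t,t'$, and equal otherwise. For $z=\pt xt$, let $\Viol(z)$ be the event that $x$ violates $C_t$. It has probability $2^{-k}$.

Let $z=\pt xt$ be the point $y^\ell$ of some block, with $\ell\ge1$, and condition on $\Viol(z)$. The $k$ variables of $C_t$ remain i.i.d.\ uniform and independent of $Z$, and the law of $Z$ is unchanged. We couple these with $I$. Extend the variables of $C_t$ to an infinite i.i.d.\ uniform sequence, and let $I\cap[n]$ be the set of its first $N$ terms, where $N$ is an independent Poisson variable of mean $k'$. Sample the rest of $I$ so that it meets $\{s\}\times[b]$ exactly when $s\in Z$; both events have probability $1-e^{-\eps}$. Then $I$ has the required law.

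Suppose $\Viol(z')$ also holds for a point $z'=\pt{x'}{t'}$ that precedes $z$ in the constellation. Then one of the following occurs.
\begin{itemize}
\item $N>k$. By Chebyshev's inequality this has probability at most $k^{-1/3}$.
\item $Z$ separates $t,t'$ and $\Viol(z')$ holds. Summed over $z'$, this has probability at most $BT2^{-k}$.
\item $z[I]=z'[I]$. By (C1), this holds for some preceding $z'$ with probability at most $e^{-w_\ell}+BTk^{-3}$.
\end{itemize}
Indeed, if the first two fail, then $x$ and $x'$ violate the same clause and so agree on $I\cap[n]$, and $I$ misses all the other coordinates where $z,z'$ differ.

By \eqref{eq:params}, $k^{-1/3}+BT2^{-k}+BTk^{-3}\le\delta^2$ for large $k$. So $z$ is the first point whose event $\Viol$ holds with probability at least $2^{-k}(1-e^{-w_\ell}-\delta^2)$. Sum over $z$, using $1-e^{-w}\ge w-w^2/2$, \eqref{eq:weights} and \eqref{eq:wtot}. This gives
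\[
p:=\P\Big[\bigcup_z\Viol(z)\Big]\ge2^{-k}(\Wtot-301\delta^2BT)\ge2^{-k}(1-301\delta)\Wtot.
\]

The number $X$ of clause indices for which this union occurs is $\mathrm{Bin}(m,p)$. If all points are valid, then $X\le\nu mBT$. Markov's inequality for $\delta^X$ gives
\[
\log\P[X\le\nu mBT]\le m\big(\nu BT\log(1/\delta)-(1-\delta)p\big)\le-m2^{-k}(1-303\delta)\Wtot.
\]
Here we used $BT\le\Wtot/\delta$ and $\log(1/\delta)\le\delta^2\log^3k$. Finally, let $\lambda=\log k+\log\log k+a\le3\log k$. For large $k$ and $n$ we have $\theta m2^{-k}\ge(1-\delta)\lambda$, and $304\delta\lambda\le a/2$. The lemma follows.
\end{proof}

\subsection{Charging Repeated Flips}

For the rest of this section we fix a block and prove Proposition~\ref{prop:entropy}. Coordinate $i\in V$ \emph{flips} at $\ell$ if $y_i^\ell\ne y_i^{\ell-1}$. Let $U$ be the set of coordinates that flip at least once, and let $F_\ell$ be the mass of those whose first flip is at $\ell$. By Lemma~\ref{lem:novelty}(b), $F_\ell\le w_\ell$. Define the \emph{slack}
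\[
S=\sum_{\ell=1}^{T-1}(w_\ell-F_\ell)=W-\mu(U)\ge0.
\]
We will show that complicated columns force the slack to be large.

Suppose $i$ flips at $\ell$ and its previous flip was at $p$. The \emph{height} of the flip at $\ell$ is $\max_{p\le s\le\ell}v(s)$. The flip is \emph{free} if its height is $v(\ell)$, and \emph{charged} otherwise. First flips are neither free nor charged. The \emph{charge} $\ch(i)$ is the sum of the heights of the charged flips of $i$. Each of these heights is at least $1$.

The maximum of $v$ on an interval of integers is attained only once. Therefore
\begin{equation}\label{eq:free}
\text{for a free flip, }v(\ell)>v(s)\text{ for all }p\le s<\ell.
\end{equation}
In particular, $\ell$ is then the first multiple of $2^{v(\ell)}$ after $p$. So a run of consecutive free flips is determined by the time of the flip preceding it and the set of values that $v$ takes on the run.

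\begin{lemma}\label{lem:charge}
We have $\theta\sum_{i\in U}\ch(i)\le(1/\delta+J)S$.
\end{lemma}
\begin{proof}
Fix $\ell$. For $0\le p\le\ell$, let $A_p$ be the event that $y^\ell[I]\ne y^s[I]$ for all $s<p$. These events shrink as $p$ grows, and each is preserved by adding elements to $I$. Also $\P(A_0^c)=0$ and $\P(A_\ell^c)=e^{-w_\ell}$.

Let $i_1,\dots,i_N$ be the coordinates that flip at $\ell$. Let $p_u$ be the time of the previous flip of $i_u$, or $0$ if there is none, and order the coordinates so that $p_1\le\dots\le p_N$. Put $g_u=1-\P(A_{p_u}^c)/\P(A_\ell^c)\in[0,1]$. We claim that
\begin{equation}\label{eq:flip}
w_\ell\ge\theta\sum_{u=1}^Ng_u.
\end{equation}

Let $M_u$ be the event that $I$ meets $\{i_1,\dots,i_u\}$, and let $x_u=\P(A_\ell\cap M_u)$, with $x_0=0$. Fix $u$ and write $A=A_{p_u}$. On $M_u$ we have $y^\ell[I]\ne y^s[I]$ for all $p_u\le s<\ell$. Hence $x_u=\P(A\cap M_u)$ and $x_{u-1}=\P(A\cap M_{u-1})$. Adding $i_u$ to $I$ maps $A\setminus M_u$ injectively into $(A\cap M_u)\setminus M_{u-1}$, and multiplies probabilities by $e^\theta-1$. Thus
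\[
x_u-x_{u-1}\ge(e^\theta-1)(\P(A)-x_u).
\]
Since $\P(A_\ell^c)\le1-x_u$,
\[
\P(A)-x_u=1-x_u-(1-g_u)\P(A_\ell^c)\ge g_u(1-x_u).
\]
Combining these bounds and using convexity of the exponential,
\[
1-x_{u-1}\ge(1-x_u)\big(1+g_u(e^\theta-1)\big)\ge(1-x_u)e^{\theta g_u}.
\]
Multiplying over $u$ and using $1-x_N\ge e^{-w_\ell}$ proves \eqref{eq:flip}.

A first flip has $g_u=1$. For a charged flip of height $h$, there is $s\in[p_u,\ell)$ with $v(s)=h>v(\ell)$. By (B1), $\P(A_{p_u}^c)\le\P(A_s^c)\le e^{-\delta(h+1)^2}$. By (B2), $w_\ell\le\delta(h^2+1)$. Therefore
\[
g_u\ge1-e^{-\delta h}\ge\frac{\delta h}{1+\delta h}\ge\frac{h}{1/\delta+J}.
\]
So \eqref{eq:flip} shows that $\theta$ times the total height of the charged flips at $\ell$ is at most $(1/\delta+J)(w_\ell-F_\ell)$. Now sum over $\ell$.
\end{proof}

\subsection{Charging Crossings}

Coordinates $i,i'$ \emph{cross} if $c_i\cap c_{i'}$, $c_i\setminus c_{i'}$ and $c_{i'}\setminus c_i$ are all nonempty.

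\begin{lemma}\label{lem:cross}
Let $G$ be a graph on $U$ whose edges are crossing pairs, and in which the neighborhood of each vertex has mass at most $\rho$. Then $\theta^2|E(G)|\le2(1+2\rho)S$.
\end{lemma}
\begin{proof}
For an edge $\{i,i'\}$, the pair $(y_i^\ell,y_{i'}^\ell)$ takes all four values. So there are three times $\ell\ge1$ at which it takes a value for the first time. At least one of them is not the first flip of $i$ or of $i'$; assign the edge to such a time. Let $E_\ell$ be the set of edges assigned to $\ell$, and let $X$ count the edges of $E_\ell$ contained in $I$.

If $y^\ell[I]=y^s[I]$ for some $s<\ell$, then $X=0$ and $I$ contains no coordinate whose first flip is at $\ell$. These two events involve disjoint sets of coordinates. Hence $e^{-w_\ell}\le e^{-F_\ell}\P[X=0]$.

Suppose $E_\ell\neq\emptyset$. Janson's inequality \cite[Theorem 2.18(ii)]{JLR00} states that $\P[X=0]\le\exp(-(\E X)^2/\Sigma)$, where $\Sigma$ is the sum of $\P[e\cup e'\subseteq I]$ over ordered pairs of intersecting edges $e,e'\in E_\ell$, including $e=e'$. With $\pi=1-e^{-\theta}\le\theta$, we have $\E X=\pi^2|E_\ell|$ and $\Sigma\le(1+2\rho)\E X$. For large $n$, $\pi^2\ge\theta^2/2$. Thus $\theta^2|E_\ell|\le2(1+2\rho)(w_\ell-F_\ell)$, and we sum over $\ell$.
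\end{proof}

We next describe columns at a coarse scale. Fix $1\le j<J$. Cut $\{0,\dots,T-1\}$ into consecutive intervals of length $2^j$. Collect these into consecutive \emph{groups} of $J$ intervals, the last group possibly having fewer. Let $|\Gamma|$ be the number of intervals in a group $\Gamma$. Let $R_\Gamma$ consist of
\begin{itemize}
\item the left endpoints of the intervals in $\Gamma$, and
\item for each $j\le j'<J$, the first multiple of $2^{j'}$ to the right of $\Gamma$, if it is less than $T$.
\end{itemize}
The last group has no elements of the second kind, so $|R_\Gamma|\le2|\Gamma|$ for every group.

Let $U_j=\{i\in U:\ch(i)<j\}$. Suppose the first flip of $i\in U_j$ lies in the interval $[q-2^j,q)$ of the group $\Gamma$. We then say that $i$ \emph{belongs to} $\Gamma$, and define its \emph{$j$-key} to be $(q,\,c_i\cap R_\Gamma)$.

\begin{lemma}\label{lem:keys}
Keys have the following properties.
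\begin{enumerate}[label=(\alph*)]
\item The $j$-key $(q,c_i\cap R_\Gamma)$ of $i\in U_j$ determines $c_i\cap[q,T)$.
\item Pairwise noncrossing elements of $U_j$ belonging to $\Gamma$ have at most $9|\Gamma|$ distinct $j$-keys.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ell_1<\ell_2<\cdots$ be the flips of $i$ strictly after $q$. The flip preceding $\ell_1$ is at a time at most $q$. So the flip at $\ell_1$ has height at least $v(q)\ge j>\ch(i)$, and must be free. Then the flip at $\ell_2$ has height at least $v(\ell_1)\ge j$, so it is free too, and so on. By \eqref{eq:free}, each $\ell_u$ is the first multiple of $2^{v(\ell_u)}$ in $[q,T)$, and $v(\ell_u)\ge j$. Hence $\ell_u\in R_\Gamma$. Also $q\in R_\Gamma$ unless $q=T$. It follows that $\ell\in[q,T)$ lies in $c_i$ if and only if the largest element of $R_\Gamma\cap[q,\ell]$ does. This proves (a).

For (b), call $c_i\cap R_\Gamma$ the trace of $i$. At most $|\Gamma|$ keys have empty trace. Any two nonempty traces are nested or disjoint. Such a laminar family has at most $2|R_\Gamma|\le4|\Gamma|$ members. It suffices to show that each nonempty trace occurs with at most two values of $q$.

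Suppose $i,i'$ have the same nonempty trace, and their keys have first entries $q>q'$. The columns $c_i,c_{i'}$ intersect and do not cross, and $\min c_{i'}<\min c_i$. So $c_i\subset c_{i'}$. After $q'$, the coordinate $i'$ flips only at multiples of $2^j$, so it is constant on $[q-2^j,q)$. This interval contains $\min c_i\in c_{i'}$. Hence $q-2^j\in c_{i'}\cap R_\Gamma=c_i\cap R_\Gamma$, and so $q-2^j$ is the least element of the trace. Thus the trace determines every value of $q$ other than the smallest.
\end{proof}

Let $\tau_j=\delta2^j/j^2$. A $j$-key is \emph{heavy} if the elements of $U_j$ having that key have mass at least $\tau_j$, and \emph{light} otherwise. Let $L_j$ be the mass of the elements of $U_j$ with a light $j$-key.

\begin{lemma}\label{lem:light}
We have $\sum_{j=1}^{J-1}L_j\le30\delta T+(24/\delta+16J^6)S$.
\end{lemma}
\begin{proof}
Fix $j$. Let $G$ join the crossing pairs in $U_j$ that belong to the same group. Since $F_\ell\le w_\ell\le2\delta J^2$, the coordinates belonging to one group have mass at most $2J^32^j\delta$. By Lemma~\ref{lem:cross},
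\[
\theta^2|E(G)|\le2(1+4J^32^j\delta)S.
\]

Select each element of $U_j$ with a light key independently with probability $\theta/\tau_j$, which is at most $1$ for large $n$. In expectation we select $L_j/\tau_j$ elements, at most $L_j/(2\tau_j)$ unordered pairs with equal keys, and at most $\theta^2|E(G)|/\tau_j^2$ edges of $G$. Delete one element from each such pair and each such edge. By Lemma~\ref{lem:keys}(b), at most $9T2^{-j}$ elements remain. Taking expectations,
\[
\frac{L_j}{2\tau_j}-\frac{\theta^2|E(G)|}{\tau_j^2}\le9T2^{-j},
\qquad\text{so}\qquad
L_j\le\frac{18\delta T}{j^2}+\left(\frac{4j^22^{-j}}{\delta}+16J^5\right)S.
\]
Summing over $j$ gives the lemma.
\end{proof}

\subsection{Upper Bounding the Entropy}

The \emph{depth} $\dep(i)$ of $i\in U$ is the least $j\in[J-1]$ such that $i\in U_j$ and its $j$-key is heavy. If there is no such $j$, set $\dep(i)=J$. In our fixed block, the depth and charge of $i$ depend only on $c_i$. So we may define $\chi(c_i)=\dep(i)+\ch(i)$.

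For each $1\le j<\dep(i)$, either $j\le\ch(i)$, or $i\in U_j$ has a light $j$-key. Lemmas~\ref{lem:charge} and~\ref{lem:light} and the bound $\mu(U)\le7\delta T$ therefore give
\begin{equation}\label{eq:chi}
\theta\sum_{i\in U}\chi(c_i)\le\mu(U)+2\theta\sum_{i\in U}\ch(i)+\sum_{j=1}^{J-1}L_j\le37\delta T+(26/\delta+18J^6)S.
\end{equation}
On the other hand, few columns have small $\chi$.

\begin{lemma}\label{lem:count}
Let $\mathcal C=\{c_i:i\in U\}$. Then $\sum_{c\in\mathcal C}e^{-5\chi(c)}\le T$.
\end{lemma}
\begin{proof}
We count the columns of depth $j$ and charge $h$ by specifying their flips in three stages.

First we specify the key and the first flip. If $j<J$, there are at most $\mu(U)/\tau_j\le7Tj^22^{-j}$ heavy $j$-keys. The key fixes $q$ and, by Lemma~\ref{lem:keys}(a), the column on $[q,T)$. It leaves at most $2^j$ choices for the first flip. If $j=J$, put $q=T$; there are at most $T$ choices for the first flip. In both cases this stage has at most $7Tj^2$ outcomes.

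Next we specify all flips up to the last charged one. The heights of the charged flips form a composition of $h$, for which there are at most $2^h$ choices. Consider a charged flip of height $g\ge1$. On the run of free flips just before it, $v$ takes values in $[g]$, so by \eqref{eq:free} this run has at most $2^g$ choices. The charged flip comes less than $2^{g+1}$ steps after its predecessor, because no multiple of $2^{g+1}$ lies between them. Together these give at most $2^{2g+1}\le8^g$ choices. So this stage has at most $16^h$ outcomes.

Finally, the remaining flips before $q$ form a run of free flips strictly between $q-2^j$ and $q$. There $v<j$, so the run has at most $2^j$ choices.

In total there are at most $7Tj^22^j16^h\le7T\cdot16^{j+h}$ such columns. At most $x$ pairs $(j,h)$ have $j+h=x$, so
\[
\sum_{c\in\mathcal C}e^{-5\chi(c)}\le7T\sum_{x\ge1}x(16e^{-5})^x\le T.\qedhere
\]
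\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Let $\Lambda(\emptyset)=0$, and let $\Lambda(c)=\log(k/\delta)+5\chi(c)\ge0$ for $c\in\mathcal C$. By Gibbs' inequality and Lemma~\ref{lem:count},
\[
H\le\frac1n\sum_{i\in[n]}\Lambda(c_i)+\log\Big(1+\sum_{c\in\mathcal C}e^{-\Lambda(c)}\Big)\le\frac1n\sum_{i\in U}\Lambda(c_i)+\frac{\delta T}{k}.
\]
Multiplying by $k'$ and applying \eqref{eq:chi},
\[
k'H\le\mu(U)\log(k/\delta)+186\delta T+(130/\delta+90J^6)S.
\]
By \eqref{eq:params}, $130/\delta+90J^6\le\log k\le\log(k/\delta)$. The result follows because $\mu(U)+S=W$ and $\delta T\le W$.
\end{proof}

\section{Stability along the Interpolation Path}\label{sec:stability}

The facts in Proposition~\ref{prop:stability} are standard, and we include short proofs. Part (c) is a form of the Blakley--Roy inequality \cite{BR65}. It plays the role of the correlation inequality in \cite{HS25}.

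\begin{proof}[Proof of Proposition~\ref{prop:stability}]
View a real function $g$ of the formula as a function of $m$ independent clauses. Its orthogonal decomposition $g=\sum_{A\subseteq[m]}g_A$ satisfies \cite[Section 8.3]{Odo14}
\[
\E g(\Phi)^2=\sum_A\E g_A^2,\qquad\E[g(\Phi)g(\Phi')]=\sum_Ae^{-\eps|A|}\,\E g_A^2,\qquad g_\emptyset=\E g.
\]
Taking $g$ to be the indicator of $\cS$ gives (a). If $g$ has degree at most $D$, each of its monomials involves at most $D$ clauses, so $g_A=0$ for $|A|>D$. Then
\[
\E(g(\Phi)-g(\Phi'))^2=2\sum_A(1-e^{-\eps|A|})\,\E g_A^2\le2\eps D\,\E g^2.
\]
Summing over the coordinates of $f$ gives (b).

For (c), let $P_1$, $P_2$, $P$ be the laws of $\Phi$, of $(\Phi,\Phi')$, and of the whole path. We may assume $p=P_2(E)>0$. The measure $Q_2=P_2(\cdot\mid E)$ is symmetric; call its marginal $Q_1$. Let $Q$ be the law of the stationary $K$-step Markov chain whose consecutive pairs have law $Q_2$. By the chain rule for relative entropy,
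\[
\KL(Q\|P)=K\,\KL(Q_2\|P_2)-(K-1)\KL(Q_1\|P_1)\le K\log(1/p).
\]
The measure $Q$ is supported on the event $\mathcal E$ that all consecutive pairs lie in $E$. Hence $\KL(Q\|P)\ge\log(1/P(\mathcal E))$, and $P(\mathcal E)\ge p^K$.
\end{proof}

\section{Proof of Hardness for Local Algorithms}\label{sec:local}

We approximate a local algorithm by one that is Lipschitz in the clauses, and then amplify Corollary~\ref{cor:stable} by concentration of measure.

Index the edge labels by positions in $[m]\times[k]$ and condition on all labels, so that $\cA$ is deterministic. The bounds below do not depend on the labels or on the local rule. For an integer $M$, let $\cA_M$ delete every clause containing a variable of degree greater than $M$, and then apply the rule of $\cA$ to the remaining factor graph.

\begin{lemma}\label{lem:truncate}
There are constants $M,L$, independent of $n$, with the following properties.
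\begin{enumerate}[label=(\alph*)]
\item $\Delta(\cA(\Phi),\cA_M(\Phi))\le\eta/4$ with probability $1-e^{-\Omega(n)}$.
\item Changing one clause of any formula changes at most $L$ coordinates of the output of $\cA_M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $0<\zeta'\le\zeta/(2k)\le1/(2k)$. The probability that some set of at most $\zeta'n$ variables meets at least $\zeta n/(2k)$ clauses is at most $2^{n+m}(k\zeta')^{\zeta n/(2k)}$. Given $\zeta$, this is at most $e^{-n}$ for small enough $\zeta'$. Outside this event, every set of at most $\zeta'n$ variables has at most $\zeta n$ variables within distance $2$.

Iterating $r+1$ times gives $\zeta_0>0$ such that, with probability $1-e^{-\Omega(n)}$, every set of at most $\zeta_0n$ variables has at most $\eta n/4$ variables within distance $r+1$. Take $M\ge k\alpha/\zeta_0$, so that at most $\zeta_0n$ variables have degree greater than $M$. The outputs of $\cA$ and $\cA_M$ can differ only within distance $r+1$ of these variables. This proves (a).

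Changing one clause moves at most $2k$ variables across the degree cutoff, and each of them lies in at most $M$ other clauses. So the two truncated factor graphs differ in at most $2kM+1$ clauses. Both have maximum degree at most $\max(M,k)$, so only boundedly many variables are within distance $r$ of these clauses. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Take $b=6$. In expectation $\Phi$ and $\Phi'$ differ in at most $\eps m=O(1)$ clauses. By Lemma~\ref{lem:truncate}(b) and Markov's inequality, $\P[\Delta_0(\cA_M(\Phi),\cA_M(\Phi'))>\eta]=o(1)$. Corollary~\ref{cor:stable} then shows that $\cA_M(\Phi)$ $(\eta,\nu)$-satisfies $\Phi$ with probability at most $e^{-1}+o(1)\le1/2$.

Let $\cS$ be the set of formulas $\Psi$ that are $(3\eta/4,\nu/2)$-satisfied by $\cA_M(\Psi)$. Let $t=\min\{\nu m/2,\eta n/(4L)\}$, and let $\mathrm{dist}$ count the clauses in which two formulas differ. If $\mathrm{dist}(\Phi,\cS)\le t$, then $\cA_M(\Phi)$ $(\eta,\nu)$-satisfies $\Phi$, with the same witness as the nearby formula in $\cS$. So $\P[\mathrm{dist}(\Phi,\cS)>t]\ge1/2$. The bounded differences inequality, applied to both tails of $\mathrm{dist}(\Phi,\cS)$, gives
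\[
\P[\Phi\in\cS]\cdot\P[\mathrm{dist}(\Phi,\cS)>t]\le e^{-t^2/m}.
\]
Thus $\P[\Phi\in\cS]\le e^{-\Omega(n)}$. If $\cA(\Phi)$ $(\eta/2,\nu/2)$-satisfies $\Phi$, then either $\Phi\in\cS$ or the event in Lemma~\ref{lem:truncate}(a) fails. Averaging over the labels completes the proof.
\end{proof}

\section{Proof of Achievability}\label{sec:achieve}

Write $\alpha=2^k\lambda/k$, where $0.9\log k\le\lambda\le\log k+\log\log k-2$. As in \texttt{Fix} \cite{Coj10}, we start from the all-true assignment, and call a true variable \emph{safe} if there is no clause in which it is the only variable supplying a true literal. The gain of $\log\log k$ comes from testing every variable many times while its surroundings change.

\begin{algorithm}\label{alg:sweep}
Let $Q=8^k$ and $R=\lceil\sqrt k\rceil$. Give each variable an independent uniform residue modulo $Q$, and set all variables to true. At step $t=1,\dots,RQ$, simultaneously set to false all variables that have residue $t$ modulo $Q$ and are currently true and safe.
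\end{algorithm}

This algorithm is $2RQ$-local. We analyze it on the Galton--Watson tree in which each variable has $\mathrm{Pois}(\alpha k)$ child clauses, each clause has $k-1$ child variables, and signs and residues are independent and uniform. Let $\phi_t$ be the probability that the root variable is false after step $t$. Put $\beta=(k-1)e^{-\lambda}/2$. Since $\lambda e^{-\lambda}$ is decreasing for $\lambda\ge1$ and $e^2/2>3.6$, we have $\lambda\beta\ge3.6$ for large $k$.

\begin{lemma}\label{lem:progress}
For all $t\in[RQ]$, we have $\phi_t-\phi_{t-1}\ge e^{-\lambda}/(2Q)$.
\end{lemma}
\begin{proof}
Only the $\mathrm{Pois}(\alpha k/2)$ clauses containing the root positively can make it unsafe. For each of them, run the algorithm separately on the subtrees of its $k-1$ children. Say the clause \emph{blocks} step $t$ if, in these runs, its other $k-1$ literals are all false after step $t-1$. While the root is true, such a clause makes no child unsafe, so the separate runs agree with the actual run. The root therefore becomes false at the first step of its residue class that no clause blocks.

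Let $E_t$ be the event that no clause blocks step $t$. The signs of a clause are independent of the separate runs, so it blocks step $t$ with probability $2^{-(k-1)}$. For $s<t$, it blocks both $s$ and $t$ with probability $2^{-(k-1)}(1-\phi_{t-1}+\phi_{s-1})^{k-1}$. By Poisson thinning,
\[
\P(E_t)=e^{-\lambda},\qquad\P(E_s\mid E_t)=\exp\Big(-\lambda\big(1-(1-\phi_{t-1}+\phi_{s-1})^{k-1}\big)\Big).
\]

We now induct on $t$. For $s=t-uQ\ge1$, the induction hypothesis gives $(k-1)(\phi_{t-1}-\phi_{s-1})\ge u\beta$. Using $1-e^{-x}\ge0.6\min(x,1)$,
\[
\sum_{u\ge1:\ t-uQ\ge1}\P(E_{t-uQ}\mid E_t)\le\sum_{u\ge1}e^{-0.6u\lambda\beta}+Re^{-0.6\lambda}\le\frac1{e^2-1}+Rk^{-0.54}\le\frac12.
\]
So with probability at least $e^{-\lambda}/2$, step $t$ is the first unblocked step in its residue class. Independently, the root has this residue with probability $1/Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:achieve}]
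We use the standard local convergence in probability of the labelled factor graph (see \cite[Section 8.1]{BH22}). It implies that the fraction of clauses violated by Algorithm~\ref{alg:sweep} converges in probability to the probability that the algorithm violates a root clause attached, with uniform signs, to $k$ independent copies of the tree above.

A clause with a positive literal is satisfied initially. Since only safe variables change, it can become violated only if two of its variables change at the same step. They must then have equal residues, which has probability at most $k^2/Q$. An all-negative clause never makes a true variable unsafe, so its $k$ subtrees evolve independently. It is violated at the end with probability $(1-\phi_{RQ})^k$. By Lemma~\ref{lem:progress}, $k\phi_{RQ}\ge R\beta\ge3\sqrt k/\log k$. The limiting fraction is thus at most
\[
k^28^{-k}+2^{-k}e^{-3\sqrt k/\log k}\le\nu_0/2,
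\]
which proves (a).

Part (b) follows from (a) and the simulation result \cite[Proposition 8.2]{BH22}. It states that if $\alpha k,k-1\ge2$, then for every $r$-local algorithm and every $\eta_0>0$ there are $D,\gamma$ independent of $n$ and a random degree-$D$ polynomial $f$ with $\E\|f\|_2^2\le\gamma n$ such that, under a suitable coupling and with probability $1-o(1)$, $f$ equals the $\pm1$ encoding of the algorithm's output in all but $\eta_0n$ coordinates.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have placed the threshold of the approximate search problem, for local algorithms and low degree polynomials, between $\alpha_k(-2)$ and $\alpha_k(10^6)$. Several questions remain.

\paragraph{The constant term.}
Our entropy bound loses an additive constant per flipped variable, so it does not identify the third term of the threshold. It would be interesting to know whether this term is the reconstruction constant $\gamma_*$, or whether stable algorithms can go further by finding atypical solutions.

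\paragraph{Exact solutions.}
Algorithm~\ref{alg:sweep} leaves a tiny fraction of clauses violated. We have not shown that a repair stage, like the later phases of \texttt{Fix}, can turn its output into a nearby exact solution.

\paragraph{Other problems.}
Propositions~\ref{prop:construct} and~\ref{prop:entropy} are statements about paths in a hypercube. The form of the constraints enters the multi-OGP only through Lemma~\ref{lem:energy}. This suggests that the same constellations may give second order bounds for other Boolean constraint satisfaction problems, such as NAE-$k$-SAT and hypergraph $2$-coloring.

\end{document}
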